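\documentclass[12pt]{article}
\usepackage[margin=24truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_l}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\rec}{\mathrm{rec}^T}
\newcommand{\rb}{\overline{r}}
\newcommand{\LG}[1]{$(\mathrm{LG}_{#1})$}
\newcommand{\hotimes}{\mathbin{\widehat{\otimes}}}
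\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{length}

\begin{document}

\begin{center}
\textbf{Ihara avoidance and the monodromy operators of automorphic Galois representations over CM fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

Abstract: Let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_n$ over a CM field. We give a short proof of Matsumoto's theorems on the local-global compatibility for $\pi$ at $p \neq l$, including the monodromy operators. The proof is a single patching argument, applied to $\pi$ itself, and it uses no potential automorphy. It also removes his assumptions of self-duality and of sufficiently regular weight. The same patched complex shortens his proof of the Ramanujan conjecture for $n=2$.

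\tableofcontents

\section{Introduction}

Let $F$ be a CM field, possibly totally real, and let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_n(\A_F)$. Given a prime $l$ and an isomorphism $\iota:\Qlb\to\mathbb{C}$, the works \cite{HLTT} and \cite{Sch} attach to $\pi$ a semisimple representation $r_\iota(\pi):G_F\to\GL_n(\Qlb)$. At a finite place $v\nmid l$ one expects
\begin{equation}\tag{$\mathrm{LG}_v$}
\iota\mathrm{WD}(r_\iota(\pi)|_{G_{F_v}})^{F\text{-}ss}\cong \mathrm{rec}_{F_v}(\pi_v|\det|_v^{\frac{1-n}{2}}).
\end{equation}
By Varma \cite{Var}, the two sides have the same semisimplification, so only the monodromy operators are in question.

For polarizable $\pi$, they are matched using the geometry of Shimura varieties \cite{TY}, \cite{Car}. Beyond that case, Allen--Newton \cite{AN} and Yang \cite{Yang} obtained results for $n=2$, and Matsumoto \cite{Mat} obtained results for all $n$. Each of these three works rests on potential automorphy. More recently, the semisimplified statement has been extended to torsion classes \cite{Hev} and to $v\mid l$ \cite{AHTW1}. The genericity of the left side of \LG{v} remains a hypothesis in \cite{AHTW2}.

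We show here that \LG{v} can be read off from the Calegari--Geraghty patching of $\pi$ itself.

\subsection{Main theorems}

\begin{thm}\label{main}
Let $l$ be a prime with $l>n^2$ or $l\ge 2(n+1)$. Assume the following.

(1) \ $\overline{r_\iota(\pi)}$ is decomposed generic.

(2) \ $\overline{r_\iota(\pi)}|_{G_{F(\zeta_l)}}$ is absolutely irreducible.

(3) \ $\zeta_l\notin F$.

(4) \ Either (a) $\pi$ is $\iota$-ordinary, or (b) $F$ and $\pi$ are unramified above $l$ and the weight $\lambda$ of $\pi$ satisfies $\lambda_{\tau,1}-\lambda_{\tau,n}+n-1\le l-2$ for all $\tau$.

Then \LG{v} holds at every finite place $v\nmid l$.
\end{thm}

\begin{thm}\label{large}
For every $\pi$ there is a constant $c(\pi)$ with the following property. If $l>c(\pi)$ and $\overline{r_\iota(\pi)}|_{G_{F(\zeta_l)}}$ is absolutely irreducible, then \LG{v} holds at every finite place $v\nmid l$.
\end{thm}

\begin{thm}\label{two}
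Let $n=2$.

1 \ For all $l$ in a set of Dirichlet density one and all $\iota$, \LG{v} holds at every finite place $v\nmid l$.

2 \ For every finite place $v$, the representation $\pi_v$ is tempered up to a twist.
\end{thm}

\begin{rem}
These statements contain the three main theorems of \cite{Mat}.

1 \ Case (a) of Theorem \ref{main} contains \cite[Theorem 1.1]{Mat}. The proof given there uses $l\ge 2(n+1)$. For $n\ge2$ this follows from $l>n^2$ unless $(n,l)=(2,5)$, and we treat that pair in \S\ref{five}.

2 \ Theorem \ref{large} contains \cite[Theorem 1.3]{Mat}. It needs neither self-duality nor a condition on the weight. In the notation used there, it allows all but finitely many primes of $\mathcal{L}$ instead of a subset of positive density.

3 \ Theorem \ref{two} is \cite[Theorem 1.5]{Mat}, with density one in place of positive density.
\end{rem}

\subsection{New ideas in this paper}

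Consider first $n=2$. Suppose that $\pi_v$ is Steinberg while $r_\iota(\pi)$ is unramified at $v$. Patch at Iwahori level at $v$, and localize at the characteristic zero point $x$ given by $\pi$. The result is a single module $M_x$, whose fibre is a sum of copies of the dual of $\pi_v^{\Iw}$. By Nakayama's lemma, $M_x$ has no spherical vectors. Hence it is killed by the level raising element $T_v^2-(q_v+1)^2S_v$ of the centre of the Iwahori--Hecke algebra.

On the other hand, Ihara avoidance shows that the support of $M_x$ contains every component of the local lifting ring at $v$ through $x$. One of these is the unramified component, and the level raising element does not vanish on it. This is a contradiction.

For general $n$, let $\nu$ be the Jordan type of the monodromy operator on the Galois side. There is a parahoric subgroup $\fp_\nu$ such that $\pi_v^{\fp_\nu}\neq0$ implies \LG{v}. We find a central element $z_\nu$ of the Iwahori--Hecke algebra with two properties.
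\begin{itemize}
\item It kills every module without $\fp_\nu$-fixed vectors (Proposition \ref{centre}).
\item As a function of Frobenius, it is nonzero on some component through any lifting of type $\nu$ (Proposition \ref{family}).
\end{itemize}
With $z_\nu$ in place of the level raising element, the argument above goes through unchanged.

\medskip
\noindent\textbf{Comparison with the paper \cite{Mat} and other work}
\medskip

In \cite{Mat}, \LG{v} is transferred to $\pi$ from an auxiliary automorphic representation for which it is already known. In the ordinary case, the auxiliary representation is built from the Dwork family, the weight-monodromy theorem for hypersurfaces, polarizable lifts with prescribed monodromy, and a tensor product in dimension $n^2$. The other cases use a second lifting theorem and, for regular weights, dimension $8n^3$. None of this enters our proof of \LG{v}. We use only the standard inputs to patching, which \cite{Mat} also uses, and none of those inputs asserts that a monodromy operator is nonzero. The one additional point is that we apply \cite[Theorem 3.1.1]{ACC} to Frobenius elements as well as to inertia.

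Several ideas are borrowed. The parahoric criterion (Corollary \ref{criterion}) is due to Matsumoto, and we give a shorter proof of it. Ihara avoidance is due to Taylor \cite{Tay}, and its form for complexes to \cite[\S6.3]{ACC}; see also \cite{Sho}. Patching with ultrafilters is from \cite{Sch2}. The Bernstein centre is compared with a lifting ring on a patched module in \cite{CEG}, and Manning--Shotton \cite{MS} deduce Ihara's lemma from patching. Mundy \cite{Mun} uses Hecke-theoretic methods to bound monodromy from above in $p$-adic families.

The Ramanujan conjecture does require potential automorphy. There we follow Matsumoto's strategy and claim only a shorter exposition. No result of \cite{Mat} is used in our proofs.

\subsection{Organization of this paper}

Section 2 constructs $z_\nu$, and section 3 studies it on local lifting rings. Section 4 proves Theorem \ref{main}. Section 5 deduces Theorems \ref{large} and \ref{two}.

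\subsection{Notation}

Frobenius elements are geometric, and $\rec(\pi_v)$ denotes $\iota^{-1}$ of the right side of \LG{v}. We identify $\Qlb$ with $\mathbb{C}$ by $\iota$. We write $\Iw$ for the Iwahori subgroup and $\Iw_1$ for its pro-unipotent radical. We write $r_w$ for $r|_{G_{F_w}}$. Local components of cuspidal representations are generic \cite{Sha}.

The field $E/\Q_l$ is finite and sufficiently large, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. For $\iota$-ordinarity see \cite[\S5]{Ger}. The relation $\rho\sim\rho'$ of \cite[\S\S1.3, 1.4]{BLGGT} says that two local liftings lie on a common component of the generic fibre of the lifting ring (the potentially crystalline one at places above $l$).

A residual representation $\rb$ of $G_F$ is decomposed generic if there is a prime $p\ne l$, totally split in $F$, such that for each $w\mid p$, $\rb$ is unramified at $w$ and the eigenvalues of $\rb(\Frob_w)$ satisfy $\alpha_i/\alpha_j\neq p$ for $i\neq j$. This is weaker than the full decomposed genericity assumed in \cite{Mat}.

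\section{Some observations on parahoric fixed vectors}

In this section $K/\Q_p$ is finite with residue cardinality $q$, and $p\neq l$. The monodromy type $\nu(r)$ of a Weil--Deligne representation $r$ is the partition given by the Jordan blocks of its monodromy operator. For a partition $\nu=(\nu_1,\dots,\nu_k)$ put $\|\nu\|=\sum\nu_j^2$.

\begin{lem}\label{segments}
Let $\pi$ be an irreducible generic representation of $\GL_n(K)$, and let $r$ be Frobenius semisimple with $r^{ss}\cong\rec(\pi)^{ss}$. If $\|\nu(r)\|\ge\|\nu(\rec(\pi))\|$, then $r\cong\rec(\pi)$.
\end{lem}

\begin{proof}
The indecomposable summands of $r$ correspond to segments $\{s,s(1),\dots,s(m-1)\}$ with $s$ irreducible, and such a summand contributes $m^2\dim s$ to $\|\nu(r)\|$. Two segments are linked if their union is a segment strictly containing both. Replacing a linked pair by its union and its intersection preserves $r^{ss}$ and strictly increases $\|\nu(r)\|$. After finitely many such steps, no linked pair remains.

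A multiset of segments without linked pairs is determined by its semisimplification. Indeed, its maximal members are the maximal segments in the support, and we can remove one copy of each and induct. By \cite[Theorem 9.7]{Zel}, $\rec(\pi)$ has no linked pair. So the process ends at $\rec(\pi)$, and the assumed inequality forces it to have no steps.
\end{proof}

Let $\nu$ be a partition of $n$, and let $c_a=\#\{j:\nu_j\ge a\}$. We write $\fp_\nu$ for the standard parahoric subgroup with block sizes $c_1,c_2,\dots$. Let $\Omega_\nu$ be the multiset $\{l^jq^{-i}:1\le j\le k,\ 0\le i<\nu_j\}$.

\begin{lem}\label{parahoric}
Let $\pi$ be an irreducible representation of $\GL_n(K)$ with $\pi^{\Iw}\neq0$.

1 \ If $\pi$ is generic and $\pi^{\fp_\nu}\neq0$, then $\|\nu(\rec(\pi))\|\le\|\nu\|$.

2 \ If the Frobenius eigenvalues of $\rec(\pi)$ are $\Omega_\nu$, then $\pi^{\fp_\nu}\neq0$.
\end{lem}

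\begin{proof}
For representations $\sigma_i$ of $\GL_{m_i}(K)$, the Iwasawa and Bruhat decompositions give
\[
(\sigma_1\times\dots\times\sigma_t)^{\fp_\nu}\cong\bigoplus_{A}\ \bigotimes_i\sigma_i^{\fp(A_i)}.
\]
Here $A$ runs over the matrices of nonnegative integers with row sums $m_i$ and column sums $c_a$, and $\fp(A_i)$ is the parahoric subgroup whose block sizes are the entries of the $i$-th row.

1 \ By \cite[Theorem 9.7]{Zel}, $\pi$ is a product of unramified twists of Steinberg representations, of sizes $m_i$ say. These have no vector fixed by a standard parahoric subgroup larger than $\Iw$. So some $A$ has all its entries in $\{0,1\}$, and
\[
\sum_i m_i^2=\sum_{a,b}\sum_iA_{ia}A_{ib}\le\sum_{a,b}\min(c_a,c_b)=\|\nu\|.
\]

2 \ The numbers $l^j$ are distinct modulo $q^{\mathbb{Z}}$. Hence $\pi\cong\sigma_1\times\dots\times\sigma_k$, where $\sigma_j$ is an irreducible subquotient of an unramified principal series of $\GL_{\nu_j}(K)$ \cite[Proposition 8.6]{Zel}. Each $\sigma_j$ has Iwahori fixed vectors \cite{Bor}. Take $A_{ja}=1$ for $a\le\nu_j$ and $A_{ja}=0$ otherwise.
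\end{proof}

\begin{cor}\label{criterion}
Let $\pi$ be as in the introduction, let $v\nmid l$, and let $\nu$ be the monodromy type of $r_\iota(\pi)$ at $v$.

1 \ If $\pi_v^{\fp_\nu}\ne0$, then \LG{v} holds.

2 \ If a cuspidal solvable CM base change of $\pi$ satisfies \LG{w} for some $w\mid v$, then $\pi$ satisfies \LG{v}.
\end{cor}

\begin{proof}
By \cite{Var} and Lemma \ref{segments}, it suffices to show $\|\nu\|\ge\|\nu(\rec(\pi_v))\|$. In case 1 this is Lemma \ref{parahoric}. In case 2 the two monodromy types are equal, since restriction to an open subgroup does not change them.
\end{proof}

Let $\cH$ be the Iwahori--Hecke algebra of $\GL_n(K)$ over $\cO$. By Bernstein's theorem (see \cite{HKP}), it is finite over its centre $Z=\cO[Y_1,\dots,Y_n,Y_n^{-1}]$. We normalize $Y_i$ to act on $\pi^{\Iw}$ by the $i$-th elementary symmetric function of the Frobenius eigenvalues of $\rec(\pi)$. Thus $z\in Z$ can be evaluated at any invertible matrix, through its characteristic polynomial.

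\begin{prop}\label{centre}
There is an element $z_\nu\in\cO[Y_1,\dots,Y_n]$ which lies in the two-sided ideal $\cH[\fp_\nu]\cH$ and is nonzero at the matrices with eigenvalues $\Omega_\nu$.
\end{prop}

\begin{proof}
Put $\overline{\cH}=(\cH/\cH[\fp_\nu]\cH)[1/l]$, and let $J$ be the kernel of $Z[1/l]\to\overline{\cH}$. Then $\overline{\cH}$ is a finite faithful $Z[1/l]/J$-module.

Suppose that $J$ vanishes at $\Omega_\nu$. By Nakayama's lemma, the fibre of $\overline{\cH}$ at this point is a nonzero finite-dimensional algebra, so it has a simple module over $\Qlb$. By \cite{Bor}, this module is $\pi^{\Iw}$ for an irreducible $\pi$. This $\pi$ has Frobenius eigenvalues $\Omega_\nu$ and $\pi^{\fp_\nu}=0$, contrary to Lemma \ref{parahoric}.

So some element of $J$ is nonzero at $\Omega_\nu$. Multiply it by suitable powers of $l$ and $Y_n$.
\end{proof}

\section{Irreducible components of local lifting rings}

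Let $B$ be a complete Noetherian local $\cO$-algebra of dimension $d$ with residue field $\F$. We call the $d$-dimensional components of $\Spec B$ the top components. We say that $B$ has property (U) if no top component lies in the special fibre, and each $(d-1)$-dimensional component of $\Spec B/\varpi$ lies on exactly one top component.

Fix $\overline{\rho}:G_K\to\GL_n(\F)$ with $l>n$, and let $R^\square$ be its universal lifting ring. We use the following known facts.

\begin{prop}\label{rings}
1 \ \cite[Proposition 3.1]{Tay}, \cite[Propositions 3.16, 3.17]{Th}. Let $p\neq l$ and let $\overline{\rho}$ be unramified. The ring $R^1$ of liftings with unipotent inertia is equidimensional of dimension $n^2+1$ and has property (U).

2 \ (Same references.) Suppose also that $\overline{\rho}$ is trivial and $q\equiv1\bmod l$. Let $\chi=(\chi_1,\dots,\chi_n)$ be distinct characters of the residue field's unit group, of order dividing $l$. Let $R^\chi$ classify the liftings on which inertia has characteristic polynomial $\prod(X-\chi_i)$. Then $\Spec R^\chi$ is irreducible of dimension $n^2+1$, its generic point has characteristic zero, and $R^\chi/\varpi=R^1/\varpi$.

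3 \ \cite[Theorem 3.3.8]{Kis}, \cite[Lemma 2.4.1]{CHT}. Let $p=l$. A nonzero crystalline lifting ring of regular weight is $\cO$-flat, is equidimensional of dimension $1+n^2+[K:\Q_l]\frac{n(n-1)}2$, and has regular generic fibre. It is a power series ring over $\cO$ if $K/\Q_l$ is unramified and, for each embedding, the Hodge--Tate weights differ by at most $l-2$.

4 \ \cite[Proposition 6.2.12]{ACC}. Let $p=l$, let $\overline{\rho}$ be trivial, and let $[K:\Q_l]>1+\frac{n(n+1)}2$. Let $\Lambda_K$ be the quotient by a minimal prime of the Iwasawa algebra of the pro-$l$ part of $(\cO_K^\times)^n$. The ordinary lifting ring $R^{\det,\mathrm{ord}}$ over $\Lambda_K$ has one top component, which dominates $\Lambda_K$ and has dimension $1+n^2+[K:\Q_l]\frac{n(n+1)}2$. The other components have dimension smaller by at least $2$. In particular, this ring has property (U).
\end{prop}

We take $E$ so large that the components of these rings and of their special fibres are geometrically irreducible. The top components of a completed tensor product are then the products of top components, and likewise modulo $\varpi$ \cite[Lemma 3.3]{BLGHT}. In particular, (U) passes to completed tensor products.

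For $p\ne l$ put $z_\nu^{\mathrm{gal}}=z_\nu(\rho^{\mathrm{univ}}(\Frob_K))\in R^\square$.

\begin{prop}\label{family}
Let $p\ne l$, let $\overline{\rho}$ be trivial, and let $\rho$ be an $\cO$-point of $R^1$ of monodromy type $\nu$. Then $\rho$ lies on a component of $\Spec R^1$ on which $z_\nu^{\mathrm{gal}}$ is not identically zero.
\end{prop}

\begin{proof}
The lifting $\rho$ has pro-$l$ image, so it is tame. It is given by $\Phi=\rho(\Frob_K)$ and by the image $\exp N$ of a generator of tame inertia, subject to
\[
\Phi N=q^{-1}N\Phi .
\]
This relation is linear in $\Phi$. In a Jordan basis for $N$, it has a diagonal solution $\Phi'$ with eigenvalues $\Omega_\nu$.

For large $m$, put $\Phi_T=\Phi+\varpi^mT(\Phi'-\Phi)\in\GL_n(\cO[[T]])$. The pair $(\Phi_T,\exp N)$ defines a map $R^1\to\cO[[T]]$ which specializes to $\rho$ at $T=0$. The image of $z_\nu^{\mathrm{gal}}$ is the polynomial $z_\nu(\Phi_T)$. It is nonzero, because its value at $T=\varpi^{-m}$ is $z_\nu(\Phi')$. Any minimal prime of $R^1$ contained in the kernel of this map gives the required component.
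\end{proof}

\section{Patching and local-global compatibility}

Class field theory settles $n=1$, so let $n\ge2$. In this section $l$ is as in Theorem \ref{main}, and $\pi$ satisfies (1), (2) and (3). We fix $v\nmid l$ and put $r=r_\iota(\pi)$. We consider two cases:
\begin{center}
(ord) \ $\pi$ is $\iota$-ordinary; \qquad (cr) \ $\pi$ is unramified above $l$.
\end{center}
The group $\rb(G_{F(\zeta_l)})$ is adequate if $l\geq 2(n+1)$ \cite[Theorem A.9]{Th}, hence unless $(n,l)=(2,5)$. We assume that it is adequate until \S\ref{five}.

\subsection{Preliminaries}\label{prelim}

By Corollary \ref{criterion}, we may make a solvable CM base change. We take it linearly disjoint from the field cut out by $\rb$ and $\zeta_l$, and totally split at a decomposed generic prime. In case (cr) we also take it totally split above $l$. This preserves our hypotheses and cuspidality \cite[Proposition 6.5.13]{ACC}, \cite[Lemma 5.7]{Ger}. As in the deductions of Theorems 6.1.1 and 6.1.2 of \cite{ACC}, we can thus arrange the following.

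\begin{itemize}
\item[(a)] $F$ is imaginary. There is a finite set $S=S_l\sqcup R\sqcup U$, each part stable under complex conjugation, with $S_l=\{w\mid l\}$ and $v\in R$. The representation $\pi$ is unramified outside $S_l\cup R$. Every prime below $S$ or ramified in $F$ splits in an imaginary quadratic subfield of $F$.
\item[(b)] For $w\in R$, we have $\pi_w^{\Iw}\ne0$, $q_w\equiv1\bmod l$, and $\rb_w$ is trivial.
\item[(c)] $U$ contains places of two different odd residue characteristics, and $q_u\not\equiv1\bmod l$ for $u\in U$. This is possible because $\zeta_l\notin F$.
\item[(d)] In case (ord), for $w\mid l$, we have $\pi_w^{\Iw}\neq0$, $\rb_w$ is trivial, and $[F_w:\Q_l]>1+\frac{n(n+1)}2$. In case (cr), every $l$-adic place of $F^+$ has degree less than $[F^+:\Q]/4$.
\end{itemize}

We use the level $\Iw$ at $R$, the level $\Iw_1$ at $U$, and hyperspecial level outside $S$. This is neat by (c). At $S_l$ we use hyperspecial level in case (cr), and the Hida tower above $\Iw_1$ in case (ord). From now on, $\cH$ is the Iwahori--Hecke algebra at $v$, and $\chi$ is a tuple at $v$ as in Proposition \ref{rings}.

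For $w\in R\cup U$ let $R_w=R^1_w$. For $w\mid l$, let $R_w$ be the crystalline ring of weight $\lambda$ in case (cr). In case (ord), let it be the ordinary ring over the component $\Lambda_{F_w}$ through the weight of $\pi$. Put $\Lambda=\cO$ in case (cr) and $\Lambda=\widehat{\otimes}_{w\mid l}\Lambda_{F_w}$ in case (ord). This is a power series ring over $\cO$, and $\pi$ gives a point $\Lambda\to\cO$. Put
\[
A=\widehat{\otimes}_{w\in S\setminus\{v\}}R_w,\qquad P=A\hotimes R_v^\square,\qquad l_0=n[F^+:\Q]-1 .
\]

We use Taylor--Wiles data $Q$ in the sense of \cite{MT}. Each $w\in Q$ lies outside $S$, has $q_w\equiv 1\bmod l$, has residue characteristic split in an imaginary quadratic subfield, and comes with a semisimple eigenvalue $\alpha_w$ of $\rb(\Frob_w)$. Also $Q\cap Q^c=\emptyset$. Inertia at $w$ is allowed to act by a scalar on the $\alpha_w$-part, and acts trivially on the complement. Let $\Delta_Q$ be the $l$-part of $\prod_{w\in Q}\F_w^\times$.

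Let $R_Q$ be the universal deformation ring of $\rb$ on $G_{F,S\cup Q}$ with these conditions at $Q$, the conditions $R_w$ at $S\setminus\{v\}$, and no condition at $v$. It is a $\Lambda[\Delta_Q]$-algebra. The next two propositions collect the global results that we quote.

\begin{prop}\label{input}
For $*\in\{1,\chi\}$ and each $Q$, including $\emptyset$, there is a perfect complex $C^*_Q$ of $\Lambda[\Delta_Q]$-modules. In the derived category it has an action of the unramified Hecke operators outside $S\cup Q\cup Q^c$, and for $*=1$ a commuting action of $\cH^{\mathrm{op}}$. Let $T^*_Q$ be the $\Lambda[\Delta_Q]$-algebra of endomorphisms generated by the unramified Hecke operators. There is an integer $\delta$, independent of $Q$, such that the following hold.

1 \ There are equivariant isomorphisms $C^*_Q\otimes^{\mathbb{L}}_{\Lambda[\Delta_Q]}\Lambda\cong C^*_\emptyset$ and $C^1_Q\otimes^{\mathbb L}_{\cO}\F\cong C^\chi_Q\otimes^{\mathbb L}_{\cO}\F$.

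2 \ The cohomology of $C^1_\emptyset\otimes^{\mathbb{L}}_\Lambda E$ lies in an interval $[q_0,q_0+l_0]$. There is a finite set $\cT\ni\pi$ of cohomological cuspidal representations such that $H^{q_0+l_0}$ is a direct sum of Hecke eigenspaces indexed by $\pi'\in\cT$. As an $\cH^{\mathrm{op}}$-module, the $\pi'$-eigenspace is a nonzero multiple of the dual of $(\pi'_v)^{\Iw}$.

3 \ There are an ideal $I^*_Q\subset T^*_Q$ with $(I^*_Q)^\delta=0$ and a $\Lambda[\Delta_Q]$-algebra surjection $R_Q\to T^*_Q/I^*_Q$. It matches characteristic polynomials of Frobenius with Hecke polynomials, and the resulting representation $\rho_Q$ satisfies the condition $R_v^*$ at $v$.

4 \ Let $*=1$ and $z\in Z$. If $t\in T^1_Q$ lifts $z(\rho_Q(\Frob_v))$, then $(z-t)^\delta=0$ on $C^1_Q$.
\end{prop}

\begin{proof}
These are the complexes of \cite[\S\S6.5, 6.6]{ACC}, with the Taylor--Wiles levels of \cite{MT}. In case (cr), $C^*_Q$ is the shifted dual of the cochain complex of the locally symmetric space, with coefficients of weight $\lambda$ twisted by $*^{-1}$ at $v$, localized at the ideal given by $\pi$ and the $\alpha_w$. In case (ord), it is the inverse limit of the ordinary parts of these duals along the Hida tower, normalized as in \cite[\S6.6]{ACC} and tensored with $\Lambda$. The localizations and comparison maps are defined at places other than $v$, so they commute with $\cH$.

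Part 1 is \cite[Theorem 7.6]{MT} together with $\chi\equiv1\bmod\varpi$. Part 2 is \cite[Theorem 2.4.10]{ACC}, combined in case (ord) with the control theorem \cite[Corollary 5.2.16]{ACC}.

For parts 3 and 4, each of the following holds at every finite level, modulo an ideal whose nilpotence degree is bounded independently of the level.
\begin{itemize}
\item The representation $\rho_Q$ exists \cite[Theorem 2.3.7]{ACC}.
\item At $w\mid l$ it satisfies the condition $R_w$. This is \cite[Theorem 5.5.1]{ACC} in case (ord) and \cite[Theorem 4.2.15]{CN} in case (cr).
\item At $Q$ it has the required shape, compatibly with $\Delta_Q$ \cite[Theorem 7.7]{MT}.
\item For $w\in R\cup U$ and $\sigma\in W_{F_w}$, the characteristic polynomial of $\rho_Q(\sigma)$ is $\prod_i(X-t_{w,i}(\sigma))$, where the $t_{w,i}$ are the Bernstein operators \cite[Theorem 3.1.1]{ACC}.
\end{itemize}
The representations in these statements have the same characteristic polynomials modulo the sum of the ideals, by Chebotarev's theorem.

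For $\sigma$ in inertia, the last statement gives the conditions at $R$. It also gives them at $U$: there $t_{u,i}(\sigma)$ has order prime to $l$ and is residually $1$, so it equals $1$. For $w=v$ and $\sigma=\Frob_v$, the coefficients of the polynomial are the $\pm Y_i$ \cite[Proposition 2.2.7]{ACC}, which gives part 4.

Finally, an endomorphism which kills the cohomology is nilpotent of bounded degree \cite[Lemma 2.2.4]{ACC}. Since the bounds are uniform, the statements pass to the limit along the Hida tower by \cite[Lemma 2.13]{KT}, exactly as in \cite[\S6.6]{ACC}.
\end{proof}

\begin{prop}[{\cite[Proposition 6.7]{MT}}]\label{TW}
There are an integer $h$ and Taylor--Wiles data $Q_N$ $(N\ge1)$ with $|Q_N|=h$ and $q_w\equiv1\bmod l^N$ for $w\in Q_N$, with the following property. Let $R_N$ be the ring $R_{Q_N}$ framed at $S$. Then $R_N$ is a quotient of the $P$-algebra $P[[X_1,\dots,X_g]]$, where $g=h-n^2[F^+:\Q]$.
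\end{prop}

\subsection{The patched complex}\label{patch}

Choose representatives of the universal deformations over the $R_{Q_N}$ which lift a fixed one over $R_\emptyset$. Then $R_N$ is a power series ring over $R_{Q_N}$ in $n^2|S|-1$ framing variables. Let $S_N$ and $S_\infty$ be obtained by adjoining these variables to $\Lambda[\Delta_{Q_N}]$ and to $\Lambda[[\mathbb{Z}_l^h]]$. Thus $S_N$ is a quotient of $S_\infty$ by an ideal contained in $\fm_{S_\infty}^N$. Let $\fa$ be the kernel of $S_\infty\to\Lambda\to\cO$. Put
\[
R_\infty=(A\hotimes R^1_v)[[X_1,\dots,X_g]],\qquad R'_\infty=(A\hotimes R^\chi_v)[[X_1,\dots,X_g]].
\]
By Proposition \ref{rings}, in both cases these rings have dimension
\[
d=\dim\Lambda+n^2|S|+n(n-1)[F^+:\Q]+g=\dim S_\infty-l_0 .
\]

Let $C_N$, $T_N$, $I_N$ be the base changes of $C^1_{Q_N}$, $T^1_{Q_N}$, $I^1_{Q_N}$ to $S_N$. We represent $C_N$ by a minimal complex of free modules, with bases lifting fixed bases of a minimal model of $C^1_\emptyset$. Its ranks do not depend on $N$.

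Fix a nonprincipal ultrafilter on the positive integers. Since $S_\infty$ is compact, the limit along the ultrafilter is a ring homomorphism $\prod S_N\to S_\infty$. Apply it to the matrices of differentials, chain maps and homotopies. We obtain a complex $C_\infty$ of finite free $S_\infty$-modules with $C_\infty\otimes\Lambda= C^1_\emptyset$, and a homomorphism
\[
\textstyle\prod_N\End_{D(S_N)}(C_N)\longrightarrow\End_{D(S_\infty)}(C_\infty).
\]
Let $T_\infty$ and $I_\infty$ be the images of $\prod T_N$ and $\prod I_N$. Then $T_\infty$ is a finite commutative $S_\infty$-algebra, $I_\infty^\delta=0$, and $\cH^{\mathrm{op}}$ acts on $C_\infty$ commuting with $T_\infty$.

\begin{lem}\label{limit}
The surjection $\prod_NR_\infty\to\prod_N T_N/I_N\to T_\infty/I_\infty$ sends a sequence and its limit to the same element. In particular, $R_\infty\to T_\infty/I_\infty$ is surjective.
\end{lem}

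\begin{proof}
The map factors through the ultrapower $R^\dagger$ of $R_\infty$. This is a local ring with maximal ideal $\fm R^\dagger$, where $\fm=\fm_{R_\infty}$. The difference between a sequence and its limit lies in $\bigcap_k\fm^kR^\dagger$. This intersection vanishes in every Noetherian quotient of $R^\dagger$, by Krull's theorem.
\end{proof}

We therefore regard $\Spec T_\infty$ as a closed subset of $\Spec R_\infty$. It is the support of $H^*(C_\infty)$, because the annihilator of the cohomology in $T_\infty$ is nilpotent. Part 4 of Proposition \ref{input} passes to the limit:
\begin{equation}\label{zt}
(z_\nu-t)^\delta=0\ \text{ on }C_\infty\ \text{ for some }t\in T_\infty\text{ lifting }z_\nu^{\mathrm{gal}}.
\end{equation}

The same construction with $*=\chi$ gives $C'_\infty$, $T'_\infty$, $I'_\infty$ and a surjection $R'_\infty\to T'_\infty/I'_\infty$. The rings $T_N$ and $T'_N$ have the same image in the endomorphisms of $C_N/\varpi\cong C'_N/\varpi$. The two maps from $R_N$ to this image agree modulo $I_N+I'_N$, because $R_N$ is topologically generated over $S_N$ by traces of Frobenius elements. Passing to the limit, we find:
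\begin{itemize}
\item[$(\star)$] $C_\infty/\varpi\cong C'_\infty/\varpi$, the rings $T_\infty$ and $T'_\infty$ have the same image in its endomorphism ring, and the two maps from $R_\infty/\varpi=R'_\infty/\varpi$ to this image agree modulo nilpotents.
\end{itemize}

\begin{lem}\label{CM}
The localization $(C_\infty)_\fa$ has a single nonzero cohomology group $M$.

1 \ The primes of $T_\infty$ above $\fa$ are in bijection with $\cT$. If $x$ corresponds to $\pi'$, then $M_x/\fa M_x$ is a multiple of the dual of $(\pi'_v)^{\Iw}$, and the image of $x$ in $\Spec R_w$ is a lattice in $r_\iota(\pi')_w$ for each $w\in S$.

2 \ For such $x$, every minimal prime of $T_\infty$ contained in $x$ is the generic point of a top component of $R_\infty$.
\end{lem}

\begin{proof}
The ring $(S_\infty)_\fa$ is regular of dimension $d-1+l_0$. The cohomology of $(C_\infty)_\fa$ has support of dimension at most $\dim R_\infty-1=d-1$. The fibre of $(C_\infty)_\fa$ is $C^1_\emptyset\otimes^{\mathbb{L}}E$, whose cohomology is nonzero and lies in $[q_0,q_0+l_0]$. Under these conditions, the lemma of Calegari--Geraghty (\cite[Lemma 6.2]{CG}, \cite[Lemma 2.9]{KT}) says that only $M=H^{q_0+l_0}$ is nonzero and that $M$ has depth $d-1$.

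1 \ We have $M/\fa M=H^{q_0+l_0}(C^1_\emptyset\otimes^{\mathbb{L}}E)$, and $T_\infty$ acts on it through $T^1_\emptyset$. The map $T_\infty\to T^1_\emptyset$ is onto, since a given place lies outside $Q_N\cup Q_N^c$ for large $N$. The claim follows from Proposition \ref{input}, Nakayama's lemma and strong multiplicity one.

2 \ The module $M_x$ has full support over $T_{\infty,x}$ and depth at least $d-1$. So a minimal prime $\xi\subset x$ satisfies $\dim T_{\infty,x}/\xi\ge d-1$, whence $\dim T_\infty/\xi\ge d$.
\end{proof}

The next proposition is the key step.

\begin{prop}\label{key}
Let $x$ correspond to $\pi'\in\cT$, and let $\nu$ be a partition of $n$. Suppose that $z_\nu^{\mathrm{gal}}\notin\xi$ for some $\xi\in\Spec T_\infty$ with $\xi\subset x$. Then $(\pi'_v)^{\fp_\nu}\neq0$.
\end{prop}

\begin{proof}
The idempotent $e=[\fp_\nu]/(\fp_\nu:\Iw)$ acts on $M_x$, since $l$ is invertible there. Suppose $(\pi'_v)^{\fp_\nu}=0$. Then the direct summand $eM_x$ vanishes modulo $\fa$, so it is zero. Since $z_\nu\in\cH[\fp_\nu]\cH$, we get $z_\nu M_x=0$. By \eqref{zt}, $t$ is nilpotent on $M_x$. As $M_\xi\neq0$, this gives $t\in\xi$, a contradiction.
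\end{proof}

\subsection{Ihara avoidance and the proof of Theorem \ref{main}}\label{ihara}

The top components of $R_\infty$ are indexed by pairs $(\cC,\cD)$, where $\cC$ is a top component of $A$ and $\cD$ is a component of $R^1_v$. If $\xi$ is the generic point of the corresponding component, put
\[
\mu(\cC,\cD)=\sum_i(-1)^i\len H^i(C_\infty)_\xi ,
\]
which we take to be $0$ if $\xi\notin\Spec T_\infty$. Since $R_v^\chi$ is irreducible, the top components of $R'_\infty$ are indexed by $\cC$ alone. Define $\mu'(\cC)$ from $C'_\infty$ in the same way.

\begin{prop}\label{avoid}
If $A$ has property (U), then $\mu(\cC,\cD)\neq0$ if and only if $\mu'(\cC)\neq0$.
\end{prop}

\begin{proof}
Let $\xi$ and $\xi'$ be the generic points in question. Choose components of the special fibres of $\cC$ and $\cD$. Together they give a point $\overline{\xi}$ of dimension $d-1$ of $\Spec R_\infty/\varpi=\Spec R'_\infty/\varpi$. By (U), the only prime of $R_\infty$ strictly contained in $\overline{\xi}$ is $\xi$, and the only such prime of $R'_\infty$ is $\xi'$.

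Put $m=\len(R_\infty/(\xi,\varpi))_{\overline{\xi}}>0$. For a finite $T_\infty$-module $H$, we have
\[
\len(H/\varpi H)_{\overline{\xi}}-\len H[\varpi]_{\overline{\xi}}=m\cdot\len H_\xi .
\]
Indeed, both sides are additive in $H$, and they agree on the quotients of $T_\infty$ by primes. By the long exact sequence for multiplication by $\varpi$, it follows that
\[
\sum_i(-1)^i\len H^i(C_\infty/\varpi)_{\overline{\xi}}=m\,\mu(\cC,\cD).
\]
By $(\star)$ and the same computation for $C'_\infty$, the left side also equals $m'\mu'(\cC)$ with $m'>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} in the adequate case]
Under assumption (4), $A$ has property (U) by Proposition \ref{rings}. Let $x$ correspond to $\pi$, and let $\nu$ be the monodromy type of $r_v$.

By Lemma \ref{CM}, $x$ lies on a top component $(\cC,\cD_0)$ contained in $\Spec T_\infty$. At its generic point, $C_\infty$ has cohomology in one degree only, so $\mu(\cC,\cD_0)\neq0$. By Proposition \ref{avoid}, $\mu(\cC,\cD)\neq0$ for every $\cD$.

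Take for $\cD$ the component through $r_v$ given by Proposition \ref{family}. The generic point $\xi$ of $(\cC,\cD)$ then lies in $\Spec T_\infty$, is contained in $x$, and does not contain $z_\nu^{\mathrm{gal}}$. Proposition \ref{key} gives $\pi_v^{\fp_\nu}\neq0$, and Corollary \ref{criterion} gives \LG{v}.
\end{proof}

\subsection{The case $(n,l)=(2,5)$}\label{five}

This subsection is needed only when $(n,l)=(2,5)$ and $\rb(G_{F(\zeta_5)})$ is not adequate, which we now assume. Adequacy was used only in Proposition \ref{TW}. Here one dual Selmer class may survive all Taylor--Wiles places, as in \cite{KT5}. We allow one more generator and one relation, and we make the relation irreducible.

\begin{lem}\label{quadric}
There are $h$ and $Q_N$ as in Proposition \ref{TW} such that either its conclusion holds, or each $R_N$ is a quotient of $P[[X_0,\dots,X_g]]/(f_N)$, where the image of $f_N$ in $\F[[X_0,\dots,X_g]]$ has as its lowest term a quadratic form of rank at least $3$.
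\end{lem}

\begin{proof}
By \cite[Proposition A.2.1]{BLGG}, the projective image of $G_{F(\zeta_5)}$ is conjugate to $\mathrm{PSL}_2(\F_5)$ or $\mathrm{PGL}_2(\F_5)$. Hence so is that of $G_F$, which normalizes it. Write $W=\ad\rb=\F\oplus W^0$. Let $K_N$ be the field cut out by $W$ and $\zeta_{5^N}$, and put $\Xi=H^1(K_N/F,W(1))$.

The commutator subgroup of $\mathrm{Gal}(K_N/F)$ is $\mathrm{PSL}_2(\F_5)$, and $\zeta_5\notin F$. By inflation--restriction, the summand $\F(1)$ contributes nothing to $\Xi$, the space $\Xi$ is independent of $N$, and it embeds in $H^1(\mathbb{Z}/5,W^0)$. So $\dim\Xi\le1$.

We use places $w$ with $q_w\equiv1\bmod 5^N$ at which $\rb(\Frob_w)$ has distinct eigenvalues. Let $\overline{R}_Q$ be the framed ring modulo $\fm_P$, and let $V_Q$ be its tangent space. Consider a point of $\overline{R}_Q$ with values in $B=\F$ or $B=\F[\epsilon]$. Let $\rho$ be its representation, and let $e_w$ be the projector of $\rho_w$ belonging to $\alpha_w$.

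The dual Selmer group $D_Q(\rho)$ consists of the $\kappa\in H^1(G_{F,S\cup Q},\ad\rho(1))$ such that, on $G_{F_w}$ for each $w\in Q$, the class $\tr(e_w\kappa)$ is zero and $\tr((1-e_w)\kappa)$ is unramified. We have $H^0(F,\ad\rho(1))=0$, and each $w\in Q$ contributes $\dim_\F B$ to the Greenberg--Wiles formula \cite[Theorem 2.19]{DDT}. With $g=|Q|-4[F^+:\Q]$, that formula gives
\begin{equation}\label{GW}
\dim_\F\mathrm{Der}_\F(\overline{R}_Q,B)=\dim_\F D_Q(\rho)+g\dim_\F B .
\end{equation}

Let $L_\rho$ be the field cut out by $\ad\rho$ and $\zeta_{5^N}$. Suppose that $\kappa(G_{L_\rho})$ is nonzero and contained in $W(1)$ (in $\epsilon W(1)$, if $B=\F[\epsilon]$). Then one more place removes $\kappa$. To see this, take $\sigma\in G_{F(\zeta_{5^N})}$ with $\rb(\sigma)$ regular semisimple, and an eigenprojector $e$ of $\rho(\sigma)$. The span of $\kappa(G_{L_\rho})$ contains $\F$ or $W^0$, so $\tr(e\kappa(\tau))\neq0$ for some $\tau\in G_{L_\rho}$. Apply Chebotarev's theorem to $\sigma$ or to $\tau\sigma$.

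\emph{Step 1.} In this way we reach $D_Q(\rb)=\Xi$. The classes of $\Xi$ always survive, since each $\Frob_w$ has order prime to $5$ in $\mathrm{Gal}(K_N/F)$. If $\Xi=0$, then \eqref{GW} gives the first alternative. So let $\Xi=\F\eta$ with $\eta\neq0$. Then $\dim V_Q=g+1$. After adding places, we can choose a $3$-dimensional subspace $V\subset V_Q$ with $V\cap V_\emptyset=0$.

\emph{Step 2.} For $a\in V_Q$ put $\rho_a=(1+\epsilon a)\rb$. There is an exact sequence $0\to\Xi\to D_Q(\rho_a)\to\Xi$, so $D_Q(\rho_a)$ has dimension $1$ or $2$. We arrange that it has dimension $1$ for all nonzero $a\in V$.

Suppose that a cocycle $\kappa$ in $D_Q(\rho_a)$ lifts $\eta$. On $G_{K_N}$ we have $\kappa=\epsilon\beta$ for a homomorphism $\beta:G_{K_N}\to W(1)$. Let $a^0$ be the trace zero part of $a$. On $G_{K_N}$ it is a homomorphism with kernel $G_{L_{\rho_a}}$, and its image $Y$ is nonzero because $a$ is ramified at a place of $Q$.

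Assume that $\beta$ vanishes on this kernel, so that $\beta=\phi\circ a^0$ with $\phi:Y\to W(1)$ additive. The cocycle relation for $\kappa$ gives
\[
\phi(y)-\gamma\,\phi(\gamma^{-1}y)=[\eta(\gamma),y]\qquad(\gamma\in G_F,\ y\in Y).
\]
A simple $\F_5[G_F]$-submodule of $Y$ is an $\F_5$-form of $W^0$. Restrict $\phi$ to it and extend linearly. This shows that $\eta$ becomes a coboundary under $\ad:W^0(1)\to\End(W^0)(1)$. The Killing form is nondegenerate, so this map splits equivariantly, and $\eta=0$. This is a contradiction.

Hence one more place removes $\kappa$. We do this for each of the finitely many nonzero $a\in V$. The total number of places used is bounded independently of $N$, and we add further places to make it constant.

\emph{Step 3.} Write $\overline{R}_Q=\F[[X_0,\dots,X_g]]/J$. Let $J_2$ be the space of quadratic parts of elements of $J$, viewed as symmetric maps $V_Q\to V_Q^\vee$. At the point $a$, the left side of \eqref{GW} is $2(g+1)-\dim J_2a$. Thus $\dim J_2a=2-\dim D_Q(\rho_a)$. This is at most $1$ for all $a$, and it equals $1$ for nonzero $a\in V$.

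It follows that any $b,b'\in J_2$ are proportional. If $b$ has rank at least $2$, write $b'a=c(a)ba$ for $a\notin\ker b$. Additivity shows that $c$ is constant, so $b'=cb$. If both have rank $1$, evaluating at a vector outside both kernels shows that they have the same image, and symmetry makes them proportional.

So $J_2$ is spanned by a single form. It is injective on $V$, so its rank is at least $3$. Lift a corresponding element of $J$ to the kernel of $P[[X_0,\dots,X_g]]\to R_N$.
\end{proof}

In the first alternative nothing changes. In the second, patch with the variables $X_0,\dots,X_g$ and put $f=\lim f_N$. Then $f$ has the same property as the $f_N$. By Lemma \ref{limit}, it vanishes in $T_\infty/I_\infty$ and in $T'_\infty/I'_\infty$. So we may take
\[
R_\infty=(A\hotimes R_v^1)[[X_0,\dots,X_g]]/(f),
\]
and similarly for $R'_\infty$. After a linear change of variables, Weierstrass preparation makes $R_\infty$ free of rank $2$ over $(A\hotimes R^1_v)[[X_1,\dots,X_g]]$. In particular, it has dimension $d$.

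We claim that $\mathfrak{q}R_\infty$ is prime for every prime $\mathfrak{q}$ of $A\hotimes R_v^1$. Embed $(A\hotimes R^1_v)/\mathfrak{q}$ by a local homomorphism in a complete discrete valuation ring $\cO'$. By freeness, $R_\infty/\mathfrak{q}R_\infty$ embeds in $\cO'[[X]]/(f)$. This local ring is $\cO'$-flat. Its special fibre is a domain, because the associated graded ring is that of a quadric of rank at least $3$. Hence it is a domain, which proves the claim.

The same holds for $R'_\infty$. So the components of $R_\infty$, of $R'_\infty$ and of their special fibres are indexed exactly as before, with the same inclusions. Sections \ref{patch} and \ref{ihara} now apply without change, and Theorem \ref{main} is proved. \qed

\section{Applications}

\subsection{Applications to local-global compatibility}

\begin{proof}[Proof of Theorem \ref{large}]
Conditions (3) and (4)(b) of Theorem \ref{main} hold for large $l$. For (1), fix a prime $p$, totally split in $F$, above which $\pi$ is unramified. For $w\mid p$, the Frobenius eigenvalues $\alpha_{w,i}$ of $\rec(\pi_w)$ are algebraic \cite[Theorem 3.13]{Clo}. Since $\pi_w$ is generic, the numbers $\alpha_{w,i}/\alpha_{w,j}-p$ are nonzero. For large $l$ they are units at every place above $l$, so $p$ is decomposed generic for every $\iota$.
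\end{proof}

\begin{proof}[Proof of part 1 of Theorem \ref{two}]
If $F$ is totally real, then $\pi$ is polarizable and both parts are known \cite[Theorem 2.1.1]{BLGGT}. If $\pi$ is induced from a Hecke character, both parts follow from class field theory. We exclude these cases from now on.

By \cite[Lemmas 7.1.2, 7.1.3, 7.1.10]{ACC}, there is a set $\mathcal{L}$ of primes of density one with the following properties for all $l\in\mathcal{L}$ and all $\iota$. The image of $\overline{r_\iota(\pi)}$ contains a conjugate of $\mathrm{SL}_2(\F_l)$, and $r_\iota(\pi)$ is crystalline above $l$, with the Hodge--Tate weights given by $\lambda$. For $l\ge5$ the group $\mathrm{SL}_2(\F_l)$ is perfect, so it lies in the image of $G_{F(\zeta_l)}$. Now apply Theorem \ref{large}.
\end{proof}

\subsection{Application to the Ramanujan conjecture}

We follow the strategy of \cite[\S\S5.2, 6.1]{Mat}, including the choice of $l$ and the twisted induction. The lifting theorem it needs is immediate from \S\ref{patch}.

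\begin{prop}\label{minimal}
In the situation of \S\ref{prelim}, assume case (cr) and $l\ge2(n+1)$, and suppose that $\pi$ satisfies \LG{w} for all $w\in R$. Let $r'$ be a lifting of $\rb$ to $\cO$, unramified outside $S_l\cup R$. Assume the following.

1 \ For $w\mid l$, $r'_w$ is crystalline and $r'_w\sim r_w$.

2 \ For $w\in R$, there is a pure lifting $\rho_w$ with $r_w\sim\rho_w\sim r'_w$ which has the same monodromy type as $r'_w$.

Then $r'\cong r_\iota(\pi')$ for a cohomological cuspidal $\pi'$ satisfying \LG{v}.
\end{prop}

\begin{proof}
For $w\nmid l$, a lifting with generic Weil--Deligne representation lies on only one component of $R_w^\square[1/l]$ \cite[Lemma 1.3.2]{BLGGT}. This applies to $r_w$ for $w\in R\cup U$, and to the $\rho_w$. The generic fibres at $w\mid l$ are regular. Hence the point $x$ of $\pi$ lies on only one component of $R_\infty$. Its generic point $\xi$ lies in $\Spec T_\infty$, by Lemma \ref{CM}.

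Let $y$ be the limit of the maps $R_\infty\to\cO$ induced by $R_N\to R_\emptyset\to\cO$, the last map being given by $r'$. Our assumptions, together with the fact that unramified liftings are connected at $U$, give $\xi\subset y$. So $y\in\Spec T_\infty$. By Lemma \ref{limit}, $y$ lies above $\fa$, and its Hecke eigenvalues are given by $r'$. Therefore $y$ corresponds to some $\pi'\in\cT$ with $r_\iota(\pi')\cong r'$.

Let $\nu$ be the monodromy type of $r'_v$. Proposition \ref{family}, applied to $\rho_v$, gives $z_\nu^{\mathrm{gal}}\notin\xi$. We conclude by Proposition \ref{key} and Corollary \ref{criterion}.
\end{proof}

\begin{lem}\label{conj}
Let $s$ be a crystalline representation of $G_{\Q_{l^2}}$ over $\cO$, with regular Hodge--Tate weights in $[-b,b]$, where $2b\le l-2$. Suppose that the characteristic polynomials of $\overline{s}$ lie in $\F_l[X]$. Let $s^c$ be the conjugate of $s$ by a Frobenius element of $G_{\Q_l}$. Then over a finite extension, $s\sim s^c$ and $s$ is connected to a sum of crystalline characters.
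\end{lem}

\begin{proof}
By \cite[Lemma 1.4.2 and the proof of Lemma 1.4.3]{BLGGT}, there are crystalline characters $\phi_i$ of a finite unramified extension, with weights in $[-b,b]$, which lift the constituents of $\overline{s}$ and satisfy $s\sim\bigoplus\phi_i$ over a further finite extension. Then $s^c\sim\bigoplus\phi_i^c$ potentially.

On inertia, $\overline{\phi}{}_i^c=\overline{\phi}{}_i^{\,l^{\pm1}}$. By our assumption, these characters are a permutation of the $\overline{\phi}_i$. Since $2b\le l-2$, a crystalline character with weights in $[-b,b]$ is determined on inertia by its reduction. So, up to order, the $\phi_i^c$ are unramified twists of the $\phi_i$. The twists become residually trivial over a finite extension, and the lemma follows.
\end{proof}

\begin{proof}[Proof of part 2 of Theorem \ref{two}]
Discrete series are tempered up to a twist. So we may assume that $\rec(\pi_v)=\chi_1\oplus\chi_2$, with $|\chi_1/\chi_2|=|\cdot|_v^a$. We fix $m\ge1$ and show that $2m|a|<1$. Since $m$ is arbitrary, this gives $a=0$.

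\emph{Step 1: the prime $l$.} Let $\alpha_w,\beta_w$ be the Satake parameters of $\pi$. The numbers $\alpha_w/\beta_w+\beta_w/\alpha_w$ generate a number field. It is totally real, because each conjugate of $\pi$ is cuspidal, hence unitary up to a twist \cite[Theorem 3.13]{Clo}. Let $L$ be a CM field, Galois over $\Q$, containing this field and $F$.

Choose a large $l\in\mathcal{L}$ whose Frobenius in $\mathrm{Gal}(L/\Q)$ is the complex conjugation $c$. Put $r=r_\iota(\pi)$ and
\[
s=(\mathrm{Sym}^{2m}r\otimes\det r^{-m})|_{G_L}.
\]
This representation is orthogonal, and $\overline{s}|_{G_{L(\zeta_l)}}$ is irreducible. Since $l$ splits completely in $L^+$, the characteristic polynomials of $\overline{s}$ lie in $\F_l[X]$. Thus Lemma \ref{conj} applies at each $l$-adic place of $L$.

\emph{Step 2: an induced representation.} Choose a place $u\neq u^c$ of $L$, prime to $2l$, such that $s$ is unramified at $u$ and $u^c$. Let $\omega$ be a quadratic character of $G_L$ which is ramified at $u$ and unramified at $u^c$. Let $\theta$ be a sufficiently divisible power of an algebraic character whose weights are $\pm1$ according to a CM type. Then $\theta$ is residually trivial, crystalline above $l$ and unramified elsewhere, and $\theta\theta^c=1$. Put
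\[
\sigma=\mathrm{Ind}_{G_L}^{G_{L^+}}(s\omega\theta).
\]
The weights of $\theta$ are large, so $\sigma$ is Hodge--Tate regular. The reduction $\overline{\sigma}$ is orthogonal. It is irreducible on $G_{L^+(\zeta_l)}$, because $L\not\subset L^+(\zeta_l)$ and the ramification at $u$ distinguishes $\overline{s}\omega$ from its conjugate.

Let $K$ be the Galois closure over $\Q$ of the extension of $L$ cut out by $\overline{s}$ and $\omega$. By Dickson's theorem, $\mathrm{Gal}(K/L)$ is a subdirect product of groups $\mathrm{PSL}_2(k)$, $\mathrm{PGL}_2(k)$ and $\{\pm1\}$. A subdirect product of nonabelian simple groups is perfect, so the abelianization of $\mathrm{Gal}(K/L)$ is killed by $2$. Hence $\zeta_l\notin K$.

\emph{Step 3: local liftings.} Choose an imaginary quadratic field $F_0\not\subset K(\zeta_l)$. Let $\Sigma$ be a finite set of primes containing $l$, the prime below $v$, and the primes where $KF_0$ or $r$ ramifies. By \cite[Lemma A.2.1]{BLGGT}, there is a totally real Galois extension $L_1/\Q$, linearly disjoint from $KF_0(\zeta_l)$, whose completions above $\Sigma$ are as large as we like. Put $F_1=L^+L_1F_0$.

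We may assume that $F_1/F_1^+$ is split above $\Sigma$, and it is unramified at the other finite places. We may also assume that, for $w$ above $\Sigma$, $\sigma_w$ is residually trivial and has the form $s_1\theta_1\oplus s_2\theta_1^{-1}$. Here $s_1,s_2,\theta_1$ are restrictions of $s,s^c,\theta$, and they have the following properties.
\begin{itemize}
\item If $w\mid l$, then $s_1\sim s_2$, and both are connected to sums of crystalline characters. Put $\rho_w=\sigma_w$. Then $\rho_w^\vee\cong s_1\theta_1^{-1}\oplus s_2\theta_1\sim\rho_w$.
\item If $w\nmid l$, then each $s_i$ is unipotently ramified. So it is either unramified, or has regular monodromy and is pure of weight $0$. Let $\rho_w$ be obtained from $s_1\oplus s_2$ by replacing each unramified $s_i$ by the trivial representation of the same dimension. Then $\rho_w$ is pure and self-dual, it has the monodromy type of $\sigma_w$, and $\rho_w\sim\sigma_w$.
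\end{itemize}
Since $\sigma$ is defined on $G_{F_1^+}$, complex conjugation takes $\rho_w$ to $\rho_{w^c}$.

\emph{Step 4: a polarizable lifting.} If $(\ ,\ )$ is the orthogonal form on $\overline{\sigma}$, then $(x,\overline{\sigma}(c)y)$ is symmetric for each complex conjugation $c$. So $\overline{\sigma}|_{G_{F_1}}$ is polarized and totally odd, with multiplier the quadratic character of $F_1/F_1^+$. It is irreducible on $G_{F_1(\zeta_l)}$, we have $\zeta_l\notin F_1$ and $l\geq2(\dim\sigma+1)$, and the $\rho_w$ above $l$ are regular and potentially diagonalizable.

Under these conditions, \cite[Theorem 4.3.1]{BLGGT} gives a polarized lifting $\rho$ of $\overline{\sigma}|_{G_{F_1}}$, unramified outside $\Sigma$, with $\rho|_{G_{F_{1,w}}}\sim\rho_w$ at one chosen place of each conjugate pair above $\Sigma$. By Step 3, this then holds at all places above $\Sigma$.

By \cite[Theorem 4.5.1]{BLGGT}, there is a CM extension $F_2/F_1$, Galois over $\Q$ and linearly disjoint from $F_1K(\zeta_l)$ over $F_1$, such that $\rho|_{G_{F_2}}\cong r_\iota(\Pi_1)$. Here $\Pi_1$ is polarizable and unramified above $l$, and it satisfies \LG{w} for all $w\nmid l$ \cite{Car}. We have $\zeta_l\notin F_2K$. Any large prime which splits completely in $F_2K$ and is not $1$ modulo $l$ is decomposed generic for $\overline{\sigma}|_{G_{F_2}}$.

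\emph{Step 5: conclusion.} Make the base change of \S\ref{prelim} for $\Pi_1$, with $R$ the set of places above $\Sigma\setminus\{l\}$. Choose $w\in R$ above a place of $L^+$ which lies below a place of $L$ over $v$. Proposition \ref{minimal}, applied to the restriction of $\sigma$, gives a cohomological cuspidal $\Pi$ which corresponds to $\sigma$ and satisfies \LG{w}.

Since $\pi_v$ is generic, $r$ has zero monodromy at $v$. Hence $\rec(\Pi_w)$ has as direct summands the restrictions of the characters $\omega\theta(\chi_1/\chi_2)^j$ for $-m\le j\le m$. But $\Pi_w$ is generic, and unitary up to a twist. So the exponents of the indecomposable summands of its parameter lie in an open interval of length one \cite{Tad}. This gives $2m|a|<1$.
\end{proof}

\end{document}
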